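\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bY}{\bar{\mathcal{Y}}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\df}{def}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\title[Topological overlap in random simplicial complexes]{The sharp threshold for topological overlap in random simplicial complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
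\keywords{Random simplicial complexes, random hypergraphs, sharp threshold, topological overlap, high-dimensional expanders}

\begin{document}

\begin{abstract}
A $k$-dimensional complex has Gromov's topological overlap property if every continuous map to $\RR^k$ covers some point by a constant proportion of the $k$-simplices. Random complexes are known to have this property at densities of order $\frac{\log n}{n}$, after their $(k-1)$-th cohomology has vanished. For every $k\ge2$ we determine the sharp threshold. It is $\theta_k/n$ for an explicit constant $\theta_k$, both in the Linial--Meshulam model and for the downward-closure of the binomial random hypergraph. For $k=2$ it coincides with the threshold for collapsibility. For $k\ge3$ it lies strictly between the thresholds for collapsibility and for top homology, and so marks a third phase transition. As a corollary, the random minimum spanning acycle has the overlap property, although its reduced rational homology is trivial.
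\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

The binomial random graph $G(n,p)$ becomes connected at $p=\frac{\log n}{n}$, but its global structure forms much earlier, when the giant component emerges at $p=\frac1n$. From then on the graph can no longer be laid out thinly along a line. As usual, \emph{whp} means with probability tending to $1$ as $n\to\infty$.

\begin{thm}[\cite{ER,LLO}]\label{thm:graph}
Let $p=\frac cn$ for a constant $c>0$. Then whp the following holds.
\begin{enumerate}
\item If $c<1$, some continuous map $G(n,p)\to\RR$ covers every point by $O(\log n)$ edges.
\item If $c>1$, every continuous map $G(n,p)\to\RR$ covers some point by $\Omega(n)$ edges.
\end{enumerate}
\end{thm}
\noindent
Indeed, the components are small in the first case, and the tree-width is linear in the second.

The higher-dimensional analogue of the connectedness threshold is well understood. Linial and Meshulam~\cite{LM} and Meshulam and Wallach~\cite{MW} proved that the $(k-1)$-th cohomology group over $\FF_2$ of a random $k$-complex with complete $(k-1)$-skeleton vanishes at $p=\frac{k\log n}{n}$. Cooley, Del Giudice, Kang and Spr\"ussel~\cite{CDKS} found the corresponding thresholds and hitting times for complexes generated by random hypergraphs. These proofs rest on an isoperimetric inequality for cochains. Gromov found the same inequality independently, and used it to extend a theorem of Boros and F\"uredi~\cite{BF} and B\'ar\'any~\cite{Barany} from linear to continuous maps.

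\begin{thm}[\cite{Gromov}]
For every $k$ there is $\eta>0$ such that every continuous map from the complete $k$-complex on $n$ vertices to $\RR^k$ covers some point by at least $\eta\binom{n}{k+1}$ of the $k$-simplices.
\end{thm}

Families of complexes in which some point is always covered by a constant proportion of the $k$-simplices are called \emph{topological expanders}. How sparse they can be has been a guiding question in the theory of high-dimensional expansion. Random $k$-complexes are topological expanders for $p\ge\frac{C\log n}{n}$ with $C$ large, since they are then coboundary expanders~\cite{DK,Gromov}. Coboundary expansion forces cohomology to vanish, so this argument cannot work below the thresholds of~\cite{CDKS,LM,MW}.

In this paper we find the exact point at which a random complex becomes a topological expander, and thereby extend Theorem~\ref{thm:graph} to every dimension.

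\subsection{Model}

Fix $k\ge2$, and select each $(k+1)$-subset of $[n]:=\{1,\dots,n\}$ independently with probability $p$. The complex $\cY_p=\cY(k;n,p)$ consists of the selected sets and the complete $(k-1)$-skeleton. The complex $\cG_p$ of~\cite{CDKS} consists of the selected sets, their non-empty subsets and all vertices.

\begin{definition}
The \emph{overlap number} $\ov(X)$ of a finite complex $X$ of dimension at most $k$ is the least $t$ for which there is a continuous map $X\to\RR^k$ such that every point lies in the images of at most $t$ closed $k$-simplices.
\end{definition}

A map to $\RR^k$ extends continuously to any larger complex. Hence $\ov(X)$ depends only on the set of $k$-simplices, and adding one of them increases it by $0$ or $1$. In particular $\ov(\cG_p)=\ov(\cY_p)$.

\subsection{Main results}

For $j\ge1$ and $\lambda>0$, let
\[
h_j(\lambda):=\frac{\lambda}{(1-e^{-\lambda})^j}.
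\]
For $j\ge2$, let $\mu_j$ and $\lambda_j$ be the positive solutions of
\[
\frac{e^{\mu_j}-1}{\mu_j}=j\qquad\text{and}\qquad
\frac{\lambda_j(e^{\lambda_j}-1)}{e^{\lambda_j}-1-\lambda_j}=j+1 .
\]
Two topological phase transitions of $\cY_{c/n}$ are known. Apart from a few boundaries of $(k+1)$-simplices, the complex collapses to dimension $k-1$ until $c=\gamma_k:=h_k(\mu_k)$, see~\cite{AL16,ALLM}, and it has no real $k$-cycles until $c=c_k^*:=h_k(\lambda_k)$, see~\cite{AL15,LP}. For graphs we set $c_1^*:=1$. Now define
\begin{equation}\label{eq:theta}
\theta_2:=\gamma_2,\qquad\qquad
\theta_k:=h_k(\lambda_{k-1})=\frac{c_{k-1}^*}{1-e^{-\lambda_{k-1}}}\quad\text{for }k\ge3 .
\end{equation}

\begin{thm}\label{thm:main}
Let $k\ge2$ and $p=\frac cn$ for a constant $c>0$.
\begin{enumerate}
\item\label{main:sub} If $c\le\theta_k$, then whp $\ov(\cY_p)=o(n^k)$.
\item\label{main:super} If $c>\theta_k$, then there is $\eta=\eta(k,c)>0$ such that whp every continuous map $\cY_p\to\RR^k$ covers some point by at least $\eta n^k$ of the $k$-simplices.
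\end{enumerate}
The same statements hold for $\cG_p$.
\end{thm}

There are $\Theta(n^k)$ many $k$-simplices whp, so these complexes are topological expanders if and only if $c>\theta_k$. For all $k\ge3$ we have $\gamma_k<\theta_k<c_k^*$ (Lemma~\ref{lem:constants}). The first values are as follows.
\[
\begin{array}{c|cccc}
k&2&3&4&5\\\hline
\text{collapsibility, }\gamma_k&2.455&3.089&3.509&3.822\\
\text{overlap, }\theta_k&2.455&3.117&4.018&5.003\\
\text{top homology, }c_k^*&2.754&3.907&4.962&5.984
\end{array}
\]

A graph has a giant component exactly when every continuous map to a finite set has a giant fibre. Theorem~\ref{thm:main} yields a statement of the same kind in dimension $k$.

\begin{cor}\label{cor:fibre}
If $c>\theta_k$, then there is $\eta>0$ such that whp every continuous map from $\cY_{c/n}$ to any finite $(k-1)$-dimensional complex has a fibre meeting at least $\eta n^k$ of the $k$-simplices.
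\end{cor}

Since $\theta_k<c_k^*$, overlap appears before there are any large cycles, which does not happen for graphs. To illustrate this, start from the complete $(k-1)$-skeleton, go through all $(k+1)$-sets in uniformly random order, and add each one unless it creates a real $k$-cycle. The result is the random \emph{minimum spanning acycle}~\cite{HS}. It has $\binom{n-1}{k}$ many $k$-simplices and trivial reduced rational homology.

\begin{cor}\label{cor:acycle}
For every $k\ge2$ there is $\eta>0$ such that whp the minimum spanning acycle has overlap number at least $\eta n^k$.
\end{cor}

\subsection{Related work}

For linear maps, $O(n)$ random simplices already force overlap~\cite{FGLNP}. For continuous maps, Lubotzky and Meshulam~\cite{LubMesh} and Lubotzky, Luria and Rosenthal~\cite{LLR} obtained topological expanders from unions of sufficiently many random designs. Kaufman, Kazhdan and Lubotzky~\cite{KKL} and Evra and Kaufman~\cite{EK} constructed examples of bounded degree. All of these proofs verify coboundary or cosystolic expansion and apply Gromov's criterion, see~\cite{DKW}. Closest to our range of $p$ is the work of Wagner~\cite{Wagner}, who used a coarse form of expansion to show that $\cY_{C/n}$ does not embed in $\RR^{2k}$ when $C$ is large. To our knowledge, no sharp threshold for overlap was known for any $k\ge2$.

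Just above $\theta_k$ even coarse coboundary expansion fails, because the part of $\cY_p$ that survives all collapses still has cohomology of dimension $\Theta(n^k)$. We prove a weaker property, which concerns only small cochains, and show that it suffices for Gromov's argument.

Several ingredients are adapted from earlier work. Hierarchies of heavy faces appear in~\cite{ALLM,EK,KKL}. The counting of cocycles goes back to~\cite{LM,MW}, and supports are enumerated by breadth-first search in~\cite{CDKS}. A second round of exposure is used to remove homology in~\cite{HKP,LP}. The proof of Lemma~\ref{lem:field} is a variant of the Aizenman--Sims--Starr scheme, which was applied to ranks of sparse matrices in~\cite{CEGHR}.

\subsection{Paper overview}

Section~\ref{sec:prelim} collects notation and basic tools, and Section~\ref{sec:outline} explains the value of $\theta_k$ and the plan of the proof. In Section~\ref{sec:links} we compute the Betti numbers of certain links. Sections~\ref{sec:sub} and~\ref{sec:super} treat the subcritical and supercritical regimes. The main results are deduced in Section~\ref{sec:proofs}, and Section~\ref{sec:remarks} lists open problems.

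\section{Preliminaries}\label{sec:prelim}

\subsection{Cohomology terminology}

Let $\Delta$ be the full simplex on $[n]$, let $C^j$ be its space of $j$-cochains over $\FF_2$, and let $\delta$ be the coboundary operator. For $g\in C^j$, write $\|g\|$ for the proportion of $j$-simplices of $\Delta$ in the support of $g$.

\begin{prop}[\cite{Gromov,MW}]\label{prop:fill}
If $j\ge1$ and $b\in C^j$ satisfies $\delta b=0$, then $b=\delta h$ for some $h\in C^{j-1}$ with $\|h\|\le\|b\|$.
\end{prop}
\noindent
In particular, every $g\in C^{k-1}$ is within distance $\|\delta g\|$ of a coboundary. A $(k+1)$-set $\sigma$ is \emph{odd} for $g$ if $\delta g(\sigma)=1$.

For a set $K$ of $j$-simplices and a field $\FF$, let $\beta(K;\FF)$ be the dimension of the space of $j$-cycles over $\FF$ supported in $K$. Adding a simplex increases it by $0$ or $1$.

\subsection{The constants}

Let $x_j(c)$ be the largest solution in $[0,1]$ of $x=1-e^{-cx^j}$.

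\begin{lem}\label{lem:constants}
We have $\theta_2<c_2^*$, and $\gamma_k<\theta_k<c^*_k$ for $k\ge3$. Moreover, $x=x_k(c)$ has the following properties.
\begin{enumerate}
\item\label{const:sub} If $c<\theta_k$, then $x=0$ for $k=2$, and $cx<c^*_{k-1}$ for $k\ge3$.
\item\label{const:super} If $c>\theta_k$, then $kcx^{k-1}(1-x)<1$ and $cx^i>c^*_{k-i}$ for all $i\in[k-1]$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $h_1$ is increasing and exceeds $1$. For $j\ge2$, the function $h_j$ decreases up to $\mu_j$ and then increases. The function $D(\lambda):=\lambda(e^\lambda-1)/(e^\lambda-1-\lambda)$ is increasing, being the mean of a Poisson variable conditioned to be at least $2$. Thus $\mu_j$ and $\lambda_j$ both increase with $j$. For $j\ge3$ we have $e^{j-1}-1>j(j-1)$, so $\mu_j<j-1$ and $D(\mu_j)=j\mu_j/(j-1)<j$. Therefore $\mu_j<\lambda_{j-1}$, which gives the first assertion.

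If $c<\gamma_k$, then $x=0$. Otherwise $x=1-e^{-\lambda}$, where $\lambda\ge\mu_k$ solves $h_k(\lambda)=c$, and then
\[
cx^i=h_{k-i}(\lambda),\qquad kcx^{k-1}(1-x)=\frac{k\lambda}{e^\lambda-1}.
\]
Both~\ref{const:sub} and~\ref{const:super} follow from the monotonicity statements above.
\end{proof}

\subsection{Local structure and probabilistic tools}

The $(j-1)$-simplices of a $j$-complex are its \emph{ridges}. The \emph{incidence graph} joins each $j$-simplex to its $j+1$ ridges. We call its vertices \emph{nodes}. Degrees, distances and balls refer to this graph, and in this context ``simplex'' means a simplex of top dimension.

For a ridge $\tau$, let $T(\tau)$ be the rooted tree of non-backtracking walks starting at $\tau$. For a simplex $\sigma\supset\tau$, let $T(\tau,\sigma)$ be the subtree of walks whose first step is not to $\sigma$. A \emph{generation} consists of two steps. Given a property of rooted trees, we say that $\tau$ has it if $T(\tau)$ does, and that $\tau$ has it \emph{away from $\sigma$} if $T(\tau,\sigma)$ does. In the \emph{Poisson tree} $\mathbb T_j(c)$, each ridge independently has $\mathrm{Po}(c)$ child simplices, and each simplex has $j$ child ridges.

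\begin{definition}
Every rooted tree is \emph{$0$-alive}. A tree is \emph{$(s+1)$-alive} if the root has a child simplex all of whose child ridges are roots of $s$-alive subtrees.
\end{definition}
\noindent
The probability that $\mathbb T_j(c)$ is $s$-alive is the $s$-th iterate of $x\mapsto1-e^{-cx^j}$ started at $1$. It therefore decreases to $x_j(c)$. For the rest of the paper we set
\[
r:=\lfloor\log\log n\rfloor .
\]
Call a ball \emph{tidy} if it is a tree and, for every $v\in[n]$, its nodes containing $v$ form a (possibly empty) subtree. The same is then true of the nodes containing any given set. The next lemma is standard, cf.~\cite[Section~5]{ALLM}.

\begin{lem}\label{lem:local}
In $\cY_{c/n}$, whp all degrees are at most $\log n$. A ball of fixed radius about a given ridge is tidy whp, and its size has bounded moments. For a fixed number of distinct ridges $\tau$, the first $3r$ generations of the trees $T(\tau)$ can be coupled to agree whp with those of independent copies of $\mathbb T_k(c)$. Conditioned on the presence of $\sigma$, the same holds for the $k+1$ trees $T(\tau,\sigma)$.
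\end{lem}

\begin{proof}
The degree bound follows from a union bound. A breadth-first search from the given ridges is dominated by a branching process with $\mathrm{Bi}(n,c/n)$ simplices per ridge. This bounds the moments. It also shows that the expected number of nodes in $3r$ generations is $n^{o(1)}$, so whp there are at most $n^{1/4}$ of them. Until that many are found, only $O(n^{1/2})$ queried sets consist entirely of vertices already seen, and whp none of these is present. The other queries give each ridge $\mathrm{Bi}(n-O(n^{1/4}),c/n)$ children, and this law is within total variation distance $O(n^{-3/4})$ of $\mathrm{Po}(c)$.
\end{proof}

\begin{lem}\label{lem:conc}
For each ridge $\tau$ of $\cY_{c/n}$, let $X_\tau$ be determined by the ball of some fixed radius about $\tau$ and the degrees of its nodes. Suppose that $0\le X_\tau\le(\log n)^{O(1)}$, and that $X_\tau=0$ if one of these degrees exceeds $\log n$. Then $\sum_\tau X_\tau$ is within $n^k/\log n$ of its mean with probability at least $1-\exp(-n^{k-o(1)})$.
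\end{lem}

\begin{proof}
Adding or deleting a simplex changes the sum by at most $L=(\log n)^{O(1)}$. By the variance form of the bounded differences inequality~\cite{McDiarmid}, a deviation of $t$ has probability at most $2\exp\bigl(-t^2/(2cL^2n^k+2Lt)\bigr)$.
\end{proof}

\subsection{Generic maps}

A map from a finite complex to $\RR^k$ is \emph{generic} if it is linear on simplices and the coordinates of the images of the vertices are algebraically independent.

\begin{lem}\label{lem:generic}
A generic map on a complex of dimension at most $k-1$ has at most $2^{k^2}$ points in each fibre.
\end{lem}

\begin{proof}
The map is injective on each simplex. Among the simplices whose interiors meet the fibre over $z$, choose a maximal sequence $\omega_1,\dots,\omega_t$ in which each $\omega_i$ has a vertex $v_i$ lying in no earlier one. The image of $v_i$ is a rational function of $z$, the images of the other vertices of $\omega_i$, and at most $k-1$ barycentric coordinates. Comparing transcendence degrees gives $kt\le k+(k-1)t$, so $t\le k$. By maximality, all the simplices in question lie in one set of at most $k^2$ vertices.
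\end{proof}

\section{Intuition and outline of proofs}\label{sec:outline}

\subsection{Finding the threshold}

By Lemma~\ref{lem:generic}, the overlap number is small if we can push the complex into dimension $k-1$ without creating large fibres. There are two local ways to do this. First, a simplex with a ridge of degree one can be collapsed. Second, if the link of a vertex has no top cohomology, then a neighbourhood of that vertex can be pushed into dimension $k-1$.

Apply the first operation for many rounds. A simplex $\tau\cup\{v\}$ survives only if $\tau$ is alive away from it, which has probability about $x=x_k(c)$. What remains of the link of $v$ therefore lies in a random $(k-1)$-complex of density about $cx/n$. The second operation applies if $cx<c^*_{k-1}$, and by Lemma~\ref{lem:constants} this condition leads to $\theta_k$. Theorem~\ref{thm:main} says that no other strategy does better.

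\subsection{Outline of the proofs}

The subcritical proof makes this description precise. For the supercritical case, consider a map with small overlap and a point $z$ moving in from infinity. Counting modulo $2$ how often $z$ has crossed the image of each ridge gives a cochain $g_z$. It changes slowly and has few odd simplices in $\cY_p$. We want to show that $g_z$ can never drift far from the coboundaries.

For a set $F$ of ridges and $g\in C^{k-1}$, let $\|g\|_F:=\|g\cdot\mathbf 1_F\|$, and let $d_F(g)$ be the minimum of $\|g+b\|_F$ over all coboundaries $b$.

\begin{lem}\label{lem:gap}
Let $c>\theta_k$. There is a constant $C$ such that for every sufficiently small $\eps>0$ there is $\eta>0$ for which whp some set $F$ of ridges has the following properties.
\begin{enumerate}
\item\label{gap:sample} Every coboundary $b\in C^{k-1}$ satisfies $\|b\|\le C\|b\|_F+o(1)$.
\item\label{gap:gap} No $g\in C^{k-1}$ with at most $\eta n^k$ odd simplices in $\cY_{c/n}$ satisfies $\eps/2\le d_F(g)\le\eps$.
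\end{enumerate}
\end{lem}

We first expose a slightly sparser complex, and let $F$ consist of the ridges that are alive in a robust sense. The main work is to show that the cochains with few odd simplices and $\|g\|_F\le\eps$ have only $\exp(o(\eps)n^k)$ restrictions to $F$, where $o(\eps)$ refers to $\eps\to0$. We split each support into a spread-out part and a part concentrated around faces of lower dimension.
\begin{enumerate}
\renewcommand{\theenumi}{(\Roman{enumi})}
\item The spread-out part is negligible, since otherwise it would span too many cycles of the incidence graph.
\item The concentrated part essentially consists of cocycles of links. There are few of these, because the links are above their own homological thresholds.
\end{enumerate}
A union bound over the remaining randomness then gives Lemma~\ref{lem:gap}.

\section{Betti numbers of links}\label{sec:links}

Set $b_j(c):=0$ for $0\le c<c_j^*$. For $c>c_j^*$ and $x=x_j(c)$, set
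\begin{equation}\label{eq:b}
b_j(c):=\frac{c}{j+1}x^{j+1}+cx^j(1-x)-x .
\end{equation}
The following theorem is due to Erd\H{o}s and R\'enyi for $j=1$ and to Linial and Peled for $j\ge2$.

\begin{thm}[\cite{ER,LP}]\label{thm:LP}
If $c\ne c^*_j$, then $\EE\,\beta(\cY(j;n,c/n);\RR)=(b_j(c)+o(1))\binom nj$.
\end{thm}

We need this over finite fields. For a set $K$ of $j$-simplices, let $\df(K)$ be the number of simplices left uncovered by a maximum matching of the incidence graph. If $J\subseteq K$ and $\partial J$ is the set of ridges of its members, then
\begin{equation}\label{eq:def}
|J|-|\partial J|\le\df(K)\le\beta(K;\RR)\le\beta(K;\FF)
\end{equation}
for every field $\FF$. The middle inequality holds because a non-zero minor of the boundary matrix yields a matching. We also use that if finite graphs converge in the local weak sense, then the proportion of vertices covered by a maximum matching converges to a number depending only on the limit~\cite{BLS}.

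\begin{lem}\label{lem:field}
Theorem~\ref{thm:LP} holds with $\RR$ replaced by any fixed field $\FF$.
\end{lem}

\begin{proof}
Keep each ridge independently with probability $s$, and let $K$ consist of the simplices of $\cY(j;n,p)$ all of whose ridges are kept. Write $\beta=\beta(\,\cdot\,;\FF)$ and $B(s,p):=\EE\beta(K)$. Let $J$ be the union of the supports of all $j$-cycles in $K$.

Deleting a simplex lowers $\beta(K)$ exactly when it lies in $J$. Discarding a ridge that lies in $d\ge1$ simplices of $J$ lowers $\beta(K)$ by at most $d-1$, since the coefficients of a cycle on these simplices satisfy a linear relation. Discarding any other ridge has no effect. By Russo's formula,
\[
p\,\partial_pB=\EE|J|\qquad\text{and}\qquad s\,\partial_sB\le\EE\bigl((j+1)|J|-|\partial J|\bigr).
\]
Now take $p=c/(s^jn)$ and write $K_s$ for $K$. Then
\[
s\frac{d}{ds}\EE\beta(K_s)=s\,\partial_sB-jp\,\partial_pB\le\EE(|J|-|\partial J|)\le\EE\df(K_s).
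\]

Thinning $\mathbb T_j(c/s^j)$ in this way gives $\mathbb T_j(c)$. By Lemma~\ref{lem:local} and Chebyshev's inequality, the incidence graph of $K_s$ on the kept ridges therefore converges locally, in probability, to a limit that does not depend on $s$. It has $(s+o(1))(1+\frac{c}{j+1})\binom nj$ nodes whp. Hence $\EE\df(K_s)=s\,\EE\df(K_1)+o(n^j)$ for each fixed $s>0$. Also $\EE|K_s|\le scn^j$. Integrating from a fixed $s_0>0$ to $1$, with dominated convergence, gives
\[
\EE\beta(K_1)\le s_0cn^j+\EE\df(K_1)+o(n^j).
\]
As $s_0$ is arbitrary, the lemma follows from~\eqref{eq:def}.
\end{proof}

Let $\rho\subset[n]$ have size $i\in[k-1]$. A $k$-simplex $\sigma\supset\rho$ has $i$ ridges that do not contain $\rho$, and we call them \emph{outer}. Given a property $\mathcal P$ of rooted trees, let $L_\rho$ be the set of all $\sigma\setminus\rho$, where $\sigma\supset\rho$ is a $k$-simplex of $\cY_{c/n}$ whose outer ridges all have $\mathcal P$ away from $\sigma$.

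\begin{lem}\label{lem:link}
Suppose that $\mathcal P=\mathcal P(n)$ depends only on the first $r$ generations, and that its probability in $\mathbb T_k(c)$ tends to $y$, where $cy^i\neq c^*_{k-i}$. Then for every fixed field $\FF$,
\[
\EE\beta(L_\rho;\FF)=\bigl(b_{k-i}(cy^i)+o(1)\bigr)\binom{n}{k-i}.
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:field}, it suffices to couple $L_\rho$ with $\cY(k-i;n-i,cy^i/n)$ so that they differ in $o(n^{k-i})$ simplices in expectation.

First expose the set $Q$ of $k$-simplices containing $\rho$. For each $\sigma\in Q$, take an independent copy of $\cY_{c/n}$ conditioned to contain $\sigma$, and explore $r$ generations from the outer ridges of $\sigma$ in this copy. Accept $\sigma$ if they all have $\mathcal P$ away from $\sigma$. These decisions are independent, and each is positive with probability $y^i+o(1)$ by Lemma~\ref{lem:local}.

Now build $\cY_{c/n}$ from $Q$ by giving every other $(k+1)$-set the first answer it received, or a fresh answer if it was never queried. This has the correct distribution. The decision for $\sigma$ agrees with $L_\rho$ unless its exploration queried a set $\sigma'\ne\sigma$ that received a different answer elsewhere. In that case one of the two answers was positive.

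Let $M=n^{o(1)}$ bound the expected number of ridges in one exploration. Until a set $\sigma'\supset\rho$ gets a positive answer, each explored ridge lies in at most one such set. So sets containing $\rho$ cause a discrepancy with probability $O(M/n)$. All explorations together make $O(Mn^{k-i+1})$ queries in expectation. A set not containing $\rho$ has an orbit of size $\Omega(n^{k-i+2})$ under the permutations fixing $\rho$, so it is queried $O(M/n)$ times in expectation. The exploration for $\sigma$ makes at most $Mn$ queries in expectation and is independent of the others. These sets therefore cause a discrepancy with probability at most $Mn\cdot O(M/n)\cdot 2c/n=o(1)$.
\end{proof}

\section{Subcritical regime}\label{sec:sub}

\subsection{Flattening vertex stars}

\begin{lem}\label{lem:flatten}
Let $X$ be a finite complex of dimension at most $k$. Suppose that $X$ has no $k$-simplices, or that $k\ge3$ and $H^{k-1}(L;\ZZ)=0$ for every vertex link $L$. Then there is a continuous map $f\colon X\to\RR^k$ such that, for each $z\in\RR^k$, some set of at most $(k+1)2^{k^2}$ vertices meets every face of $X$ whose image contains $z$.
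\end{lem}

\begin{proof}
In the first case a generic map will do. In the second, let $B_v$ be the closed star of a vertex $v$ of $X$ in the barycentric subdivision. It is a cone whose base $L'_v$ is a subdivision of the link of $v$. These cones cover $X$ and meet one another only in their bases. Each point lies in at most $k+1$ of them, and $B_v$ meets only faces containing $v$.

Let $P$ be the $(k-1)$-skeleton of the subdivision. Then $P_v:=P\cap B_v$ is $(k-2)$-connected and contains $L_v'$. By the Hopf--Whitney theorem (see~\cite{Whitehead}), homotopy classes of maps $L_v'\to P_v$ correspond to the elements of
\[
H^{k-1}(L_v';\pi_{k-1}(P_v))=H^{k-1}(L'_v;\ZZ)\otimes\pi_{k-1}(P_v)=0 .
\]
So the inclusion $L'_v\to P_v$ extends to a map $B_v\to P_v$. These extensions combine to a map $X\to P$ that sends each $B_v$ into itself. Compose it with a generic map on $P$ and apply Lemma~\ref{lem:generic}.
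\end{proof}

\subsection{Collapsing}

Let $Y_0:=\cY_{c/n}$, and obtain $Y_{s+1}$ from $Y_s$ by deleting every $k$-simplex that has a ridge of degree one. We keep the complete $(k-1)$-skeleton throughout. By induction on $s$, every ridge of a simplex $\sigma\in Y_s$ is $s$-alive away from $\sigma$ in $Y_0$.

\begin{lem}\label{lem:delete}
If $c<\theta_k$, then whp we can delete $o(n^k)$ many $k$-simplices from $Y_r$ so that the rest satisfies the hypothesis of Lemma~\ref{lem:flatten}.
\end{lem}

\begin{proof}
If $k=2$, then $x_k(c)=0$, so $Y_r$ has $o(n^2)$ triangles in expectation and we delete them all.

Let $k\ge3$, and let $\mathcal P$ be the property of being $r$-alive. The $(k-1)$-simplices of the link of $v$ in $Y_r$ lie in $L:=L_{\{v\}}$. By Lemmas~\ref{lem:constants} and~\ref{lem:link}, $\EE\beta(L;\FF)=o(n^{k-1})$ for every fixed field $\FF$.

Delete $\beta(L;\QQ)$ simplices to obtain $L'$ without rational $(k-1)$-cycles. Then $H^{k-1}(L';\ZZ)$ is the cokernel of a matrix of full row rank in which each row has $k$ non-zero entries, all $\pm1$. By Hadamard's inequality its order is at most $k^{|L|/2}$. Hence $\prod_qq^{\beta(L';\FF_q)}\le k^{|L|/2}$, where $q$ runs over the primes. For each $q$, delete at most $\beta(L';\FF_q)$ further simplices to destroy all $(k-1)$-cycles over $\FF_q$. Now the integral cohomology vanishes in degree $k-1$. For any fixed $q_0$, the number of deleted simplices is at most
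\[
\beta(L;\QQ)+\sum_{q\le q_0}\beta(L;\FF_q)+\frac{|L|\log k}{2\log q_0},
\]
so its expectation is $o(n^{k-1})$. The vanishing of top cohomology passes to subcomplexes. We may therefore delete the corresponding $k$-simplices for all $v$, and Markov's inequality completes the proof.
\end{proof}

\begin{lem}\label{lem:sub}
If $c<\theta_k$, then whp $\ov(\cY_{c/n})=o(n^k)$.
\end{lem}

\begin{proof}
We may assume that all degrees are at most $\log n$. Take the map given by Lemmas~\ref{lem:flatten} and~\ref{lem:delete}, and extend it arbitrarily over the deleted simplices. We obtain $f\colon Y_r\to\RR^k$ that covers each point by $O(n^{k-1})$ ridges and by $o(n^k)$ many $k$-simplices.

For each $\sigma\in Y_s\setminus Y_{s+1}$, choose a ridge of degree one in $Y_s$ and retract $\sigma$ onto the union of its other ridges. Together with the identity elsewhere, this defines a continuous map $Y_s\to Y_{s+1}$. The composition $\pi\colon Y_0\to Y_r$ fixes the $k$-simplices of $Y_r$. It sends any other $k$-simplex $\sigma$ into the union of the ridges within distance $2r$ of $\sigma$. Thus $f\circ\pi$ covers each point by at most
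\[
o(n^k)+O(n^{k-1})\cdot(k\log n)^{r+1}=o(n^k)
\]
many $k$-simplices.
\end{proof}

\section{Supercritical regime}\label{sec:super}

\subsection{Overview}

This section proves Lemma~\ref{lem:gap}. Fix $\bar c$ with $\theta_k<\bar c<c$ and let $\bY:=\cY_{\bar c/n}$. Until Section~\ref{sec:sprinkle}, all trees, balls and links refer to $\bY$. The letter $C$ denotes positive constants which may change from line to line. They depend only on $k$, $c$ and $\bar c$, and never on $\eps$.

\subsection{Firm ridges}

An alive ridge may depend on long paths that do not branch. We first show that such paths can be forbidden at little cost.

\begin{definition}
Fix an integer $m\ge1$. For $0\le a\le m$ and $s\ge0$, define \emph{$(a,s)$-firm} trees as follows. No tree is $(0,s)$-firm. For $a\ge1$, every tree is $(a,0)$-firm, and a tree is $(a,s+1)$-firm if its root has
\begin{itemize}
\item two child simplices all of whose child ridges are $(m,s)$-firm, or
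\item one child simplex all of whose child ridges are $(a-1,s)$-firm.
\end{itemize}
Here a child ridge stands for the subtree below it.
\end{definition}

By induction, the property is preserved if we increase $a$, decrease $s$ or enlarge the tree. Let $q_{a,s}$ be its probability in $\mathbb T_k(\bar c)$.

\begin{lem}\label{lem:firm}
There is $m$ such that $y:=\lim_{s\to\infty}q_{m,s}$ satisfies $\bar cy^i>c^*_{k-i}$ for all $i\in[k-1]$.
\end{lem}

\begin{proof}
Let $\varphi(t):=1-e^{-\bar ct^k}$. By Lemma~\ref{lem:constants}~\ref{const:super}, any $t$ slightly below $x_k(\bar c)$ satisfies $\varphi'(t)<1$, $\varphi(t)>t$ and $\bar ct^i>c^*_{k-i}$ for all $i$. Fix such a $t$, and choose $m$ with $\varphi(t)\ge t+t/m$. We have $q_{a,s+1}=\Psi(q_{a-1,s},q_{m,s})$, where
\[
\Psi(u,w):=1-e^{-\bar cw^k}\bigl(1+\bar cw^k-\bar cu^k\bigr)
\]
is increasing in both variables for $0\le u\le w$. Moreover, $\Psi(t,t)=\varphi(t)$ and $\partial_u\Psi(u,t)\le\varphi'(t)<1$ for $u\le t$. Hence $\Psi(u,t)\ge u+t/m$ for $0\le u\le t$. Induction on $s$ now gives $q_{a,s}\ge at/m$ for all $a$ and $s$, so $y\ge t$.
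\end{proof}

Fix this $m$. From now on \emph{firm} means $(m,r)$-firm, and $F$ is the set of firm ridges.

\begin{definition}
A simplex $\sigma$ \emph{supports} its ridge $\tau$ if all its other ridges are firm away from $\sigma$. A \emph{fork} is a ridge supported by at least two simplices. A ridge $\tau$ is \emph{irregular} if, for some $a$, one of the trees $T(\tau)$ and $T(\tau,\sigma)$, $\sigma\supset\tau$, is $(a,r)$-firm but not $(a,2r)$-firm. Otherwise it is \emph{regular}.
\end{definition}

Forks lie in $F$. A regular firm ridge is supported by some simplex, and if it is firm away from $\sigma$, then by a simplex other than $\sigma$. Since $q_{a,r}-q_{a,2r}\to0$, Lemma~\ref{lem:local} shows that whp only $o(n^k)$ ridges are irregular.

\begin{lem}\label{lem:ray}
Let $g\in C^{k-1}$, let $g(\tau)=1$, and let $\sigma_1$ support $\tau$. Suppose that there is no irregular ridge and no odd simplex within distance $2m$ of $\tau$. Then there is a non-backtracking walk $\tau,\sigma_1,\tau_1,\dots,\sigma_l,\tau_l$ with $1\le l\le m$ such that $\tau_i\in F$ and $g(\tau_i)=1$ for all $i$, and $\tau_l$ is supported by two simplices other than $\sigma_l$.
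\end{lem}
\noindent
We call such a walk a \emph{ray} of $g$. Its \emph{end} $\tau_l$ is a fork.

\begin{proof}
As $\sigma_1$ is not odd, it has a ridge $\tau_1\ne\tau$ with $g(\tau_1)=1$, and $\tau_1$ is firm away from $\sigma_1$. Suppose that we have reached $\tau_i$, which is $(m+1-i,r)$-firm away from $\sigma_i$. By regularity we may replace $r$ by $r+1$ here. If two further simplices support $\tau_i$, we stop. Otherwise there is $\sigma_{i+1}\ne\sigma_i$ containing $\tau_i$ whose other ridges are $(m-i,r)$-firm away from it. On one of them $g$ is non-zero, and we call it $\tau_{i+1}$. No tree is $(0,r)$-firm, so we stop with $i\le m$.
\end{proof}

\subsection{Properties of the firm set}

From now on $L_\rho$ is defined with $\mathcal P$ the property of being firm. For $1\le|\rho|\le k-1$, let $Z_\rho$ be the space of $(k-1)$-cocycles of $\bY$ that vanish on the outer ridges of all $\sigma\supset\rho$ with $\sigma\setminus\rho\in L_\rho$. Let $z_\rho$ be the dimension of the restriction of $Z_\rho$ to the regular firm ridges containing $\rho$.

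\begin{lem}\label{lem:rigid}
Whp $\sum_\rho z_\rho=o(n^k)$.
\end{lem}

\begin{proof}
Let $|\rho|=i$, $j:=k-i$, $c':=\bar cy^i>c_j^*$ and $x:=x_j(c')$. By Markov's inequality it suffices to show that $\EE z_\rho=o(n^j)$.

Regard $L_\rho$ as a $j$-complex, and identify its ridges with the ridges of $\bY$ containing $\rho$. Each element of $Z_\rho$ then restricts to a $(j-1)$-cocycle of $L_\rho$. Let $A$ be the set of ridges that are $r$-alive in $L_\rho$. By induction on $s$, a ridge containing $\rho$ that is $(m,r+s)$-firm in $\bY$ is $s$-alive in $L_\rho$, and likewise away from any simplex. So $A$ contains all regular firm ridges that contain $\rho$.

Let $K$ consist of the simplices of $L_\rho$ that have at least $j$ ridges which are $r$-alive in $L_\rho$ away from that simplex. All ridges of such a simplex lie in $A$. The cocycle equations given by $K$ have rank $|K|-\beta(K;\FF_2)$, so
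\[
z_\rho\le|A|-|K|+\beta(L_\rho;\FF_2).
\]
By Lemma~\ref{lem:local}, the first $r$ generations of the trees of $L_\rho$ are asymptotically those of independent copies of $\mathbb T_j(\bar cq_{m,r}^i)$. As $q_{m,r}$ decreases to $y$, the probability of being $r$-alive tends to $x$. Hence
\[
\frac{\EE|A|}{\binom nj}\to x\qquad\text{and}\qquad
\frac{\EE|K|}{\binom nj}\to\frac{c'}{j+1}\bigl(x^{j+1}+(j+1)x^j(1-x)\bigr).
\]
By~\eqref{eq:b} and Lemma~\ref{lem:link}, the three expectations cancel up to $o(n^j)$.
\end{proof}

Call a $(k+1)$-subset of $[n]$ \emph{full} if all its ridges lie in $F$. Let $w(g)$ be the proportion of all $(k+1)$-sets that are both full and odd for $g$.

\begin{lem}\label{lem:dense}
Whp every coboundary $b\in C^{k-1}$ and every $g\in C^{k-1}$ satisfy
\[
\|b\|\le C\|b\|_F+o(1)\qquad\text{and}\qquad d_F(g)\le Cw(g)+o(1),
\]
where the error terms do not depend on $b$ or $g$.
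\end{lem}

\begin{proof}
An \emph{apex} of a set $U$ is a vertex $u\notin U$ such that all ridges in $U\cup\{u\}$ containing $u$ are firm. By Lemma~\ref{lem:local}, boundedly many distinct ridges are firm asymptotically independently, each with probability $y+o(1)$. By Chebyshev's and Markov's inequalities, there is a constant $\kappa>0$ such that whp all but a proportion $o(1)$ of the $k$-sets and of the $(2k+2)$-sets have at least $\kappa n$ apexes. Call these sets \emph{good}, and fix such an $F$.

For each good ridge $\tau$ choose an apex $u_\tau$ uniformly and independently. The cone $u_\tau*\partial\tau$ is a sum of $k$ firm ridges and has the same boundary as $\tau$. Thus $b(\tau)=b(u_\tau*\partial\tau)$. Averaging over $\tau$ and $u_\tau$ gives $\|b\|\le(k/\kappa)\|b\|_F+o(1)$.

Next let $\psi(\tau):=u_\tau*\partial\tau$ for good $\tau\notin F$, and $\psi(\tau):=\tau$ for all other ridges. Then $\tilde g:=g\circ\psi$ agrees with $g$ on $F$. Let $\sigma$ be a uniformly random $(k+1)$-set. Every apex takes each value with probability at most $1/(\kappa n)$. So with probability $1-o(1)$, all ridges of $\sigma$ are good, and $\sigma$ together with their apexes forms a good $(2k+2)$-set $U$.

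In that case choose a uniformly random apex $u$ of $U$. The chain $\psi(\partial\sigma)$ is a cycle supported in $F$. It is therefore the boundary of $u*\psi(\partial\sigma)$, which is a sum of full sets. Hence $\delta\tilde g(\sigma)=0$ unless $U\cup\{u\}$ contains a full set that is odd for $g$. The law of $U\cup\{u\}$ is at most $C$ times the uniform law, so this has probability at most $Cw(g)$. For some choice of the $u_\tau$ we thus have $\|\delta\tilde g\|\le Cw(g)+o(1)$. Finally, $d_F(g)\le\|\delta\tilde g\|$ by Proposition~\ref{prop:fill}.
\end{proof}

\subsection{Spread-out supports}

A subgraph $\Gamma$ of the incidence graph is \emph{$\alpha$-spread} if every $(k-1)$-subset of $[n]$ lies in at most $\alpha n$ ridges of $\Gamma$. We write $v(\Gamma)$ and $e(\Gamma)$ for its numbers of nodes and edges.

\begin{lem}\label{lem:sparse}
Let $\xi>0$. If $\alpha>0$ is sufficiently small, then whp every $\alpha$-spread subgraph satisfies $e(\Gamma)-v(\Gamma)\le\xi e(\Gamma)+o(n^k)$.
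\end{lem}

\begin{proof}
It suffices to show that the connected $\alpha$-spread subgraphs with $e(\Gamma)-v(\Gamma)>\xi e(\Gamma)$ have $o(n^k)$ edges in total, in expectation. Let such a graph have $t$ simplices, and hence at most $kt+1$ ridges. Explore it by breadth-first search from a ridge, revealing each simplex together with its neighbours in $\Gamma$. Call a simplex \emph{closing} if at least two of its neighbours were already known. A closing simplex raises $e-v$ by at most $k$, and any other simplex leaves it unchanged. So at least $\xi t/k$ simplices are closing.

There are at most $n^k$ starting ridges. There are at most $C^t$ ways to specify how many simplices are found from each ridge, which of their ridges are neighbours in $\Gamma$, and which simplices are closing. Each simplex is then determined by one further vertex. For a closing simplex this vertex has been seen before, and it extends a $(k-1)$-subset of the current ridge to a known ridge of $\Gamma$. This leaves at most $\min\{k+t,k\alpha n\}$ choices instead of $n$. The simplices are all present with probability $(\bar c/n)^t$. The expectation is therefore at most
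\[
n^k\sum_{t\ge1}C^t\min\Bigl\{\frac{k+t}{n},k\alpha\Bigr\}^{\xi t/k}.
\]
For small $\alpha$ the $t$-th term is at most $2^{-t}$, and each term tends to $0$. So the sum is $o(1)$.
\end{proof}

\subsection{Counting small cochains}

For $\eps>0$ and $0\le i\le k-1$, set
\[
\alpha_i:=\eps^{3^{-i}},\qquad\alpha:=\alpha_{k-1},\qquad\eta:=(\alpha\eps)^2 .
\]
Let $\mathcal A$ be the set of restrictions to $F$ of those $g\in C^{k-1}$ which satisfy $\|g\|_F\le\eps$ and have at most $\eta n^k$ odd simplices in $\bY$.

\begin{lem}\label{lem:count}
If $\eps$ is sufficiently small, then whp $|\mathcal A|\le\exp\bigl(C\alpha\eps\log(1/\eps)\,n^k\bigr)$.
\end{lem}

\begin{proof}
Consider such a $g$, and let $A$ be its support in $F$. For $|\rho|\le k-1$, let $d(\rho)$ be the proportion of the ridges containing $\rho$ that lie in $A$. Call $\rho$ \emph{heavy} if $d(\rho)>\alpha_{|\rho|}$. The empty set is not heavy. We associate with $g$
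\begin{itemize}
\item the set $O$ of its odd simplices in $\bY$;
\item the family $\cR$ of inclusion-minimal heavy sets;
\item the set $S$ of all ridges containing a member of $\cR$;
\item the set $D$ of forks in $A\setminus S$.
\end{itemize}
A ridge is \emph{clean} if the ball of radius $66m$ about it is tidy, contains no irregular ridge and no element of $O$, and its ridges together contain at most one member of $\cR$. Otherwise it is \emph{dirty}. Tidiness has the following consequence.
\begin{equation}\label{eq:star}
\parbox{0.82\textwidth}{If $\tau\notin S$ is clean, then no path in its ball that joins two ridges of $S$ passes through $\tau$.}
\end{equation}

\emph{Step 1: whp, for all $g$, the number $N_0$ of dirty ridges is at most $C\alpha\eps n^k$.}
By Lemmas~\ref{lem:local} and~\ref{lem:conc}, whp only $o(n^k)$ of the balls are not tidy, and the sum of the squared sizes of the balls is at most $Cn^k$. At most $((k+1)\eta+o(1))n^k$ ridges are irregular or lie in an element of $O$. By the Cauchy--Schwarz inequality, at most $C\sqrt\eta\,n^k=C\alpha\eps n^k$ balls contain one of them.

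Now fix a family $\cR$ that arises as above from some set $A$ of at most $\eps\binom nk$ ridges. Let $(\rho,\rho')$ be a uniformly random pair of sets of sizes $i,j\in[k-1]$ with intersection of size $l$. They can be distinct members of $\cR$ only if $l<\min\{i,j\}$, both sets are heavy, and $\rho\cap\rho'$ is not. By Markov's inequality, $\rho$ is heavy with probability at most $\eps/\alpha_i$. Given $\rho$ and a non-heavy intersection, $\rho'$ is heavy with probability at most $(1+o(1))\alpha_l/\alpha_j$. Since $\alpha_l=\alpha_{l+1}^3\le\alpha_i\alpha_j\alpha$, the product is at most $2\alpha\eps$.

The ball about a uniformly random ridge has a law that is invariant under permutations of $[n]$, and its size has bounded second moment. So the expected number of balls whose ridges contain two members of $\cR$ is at most $C\alpha\eps n^k$. There are only $2^{O(n^{k-1})}$ families $\cR$. Lemma~\ref{lem:conc} and a union bound complete this step.

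\emph{Step 2: whp, for all $g$, we have $|D|\le C\alpha\eps n^k$.}
For each clean $\tau\in D$ and each simplex supporting it, choose a ray by Lemma~\ref{lem:ray}. Let $\Gamma$ be the union of the chosen rays that avoid $S$. By~\eqref{eq:star}, at most one ray from $\tau$ meets $S$, so every clean element of $D$ lies on an edge of $\Gamma$. Hence $|D|\le e(\Gamma)+N_0$. All ridges of $\Gamma$ lie in $A\setminus S$, so $\Gamma$ is $\alpha$-spread.

Call a clean $\tau\in D$ an \emph{exit} if it is supported by some $\sigma$ such that the edge $\tau\sigma$ is not in $\Gamma$. The corresponding ray then meets $S$. Two exits have distance more than $64m$ in $\Gamma$. Otherwise we could extend a shortest path between them along these two rays until it reaches $S$ at both ends, contradicting~\eqref{eq:star}.

Call a node of $\Gamma$ \emph{special} if it is an exit or a dirty ridge. A non-special node in $D$ is adjacent in $\Gamma$ to all simplices that support it. It follows that all leaves of $\Gamma$ are special, and that the end of each ray forming $\Gamma$ is special or has degree at least $3$.

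The balls of radius $32m$ in $\Gamma$ about the exits are disjoint. Each of them has at least $32m$ edges or is an entire component. In the latter case it is a tree, and it has a leaf other than the exit, which must be dirty. The number $N_1$ of special nodes therefore satisfies
\[
N_1\le\frac{e(\Gamma)}{32m}+2N_0 .
\]

Let $V^*$ be the set of nodes of $\Gamma$ that are special or have degree at least $3$. All other nodes have degree $2$. Following a ray towards its end shows that every edge is among the first $2m$ edges of a path that leaves $V^*$ and continues through nodes outside $V^*$. Hence
\[
e(\Gamma)\le2m\sum_{u\in V^*}\deg_\Gamma(u)
\le2m\Bigl(3\sum_{u\in V^*}(\deg_\Gamma(u)-2)+4N_1\Bigr)
=12m\bigl(e(\Gamma)-v(\Gamma)\bigr)+8mN_1 .
\]
Lemma~\ref{lem:sparse} with $\xi=1/(48m)$ now gives $e(\Gamma)\le\frac12e(\Gamma)+16mN_0+o(n^k)$. The claim follows from Step~1.

\emph{Step 3: whp each triple $(O,\cR,D)$ gives at most $2^{N_0+o(n^k)}$ elements of $\mathcal A$.}
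The triple determines $S$ and the set of dirty ridges. The difference of two cochains with this triple lies in the space $W$ of $(k-1)$-cocycles of $\bY$ that vanish on all forks outside $S$. Let $W'$ be the subspace of those that also vanish on all dirty ridges. Its codimension in $W$ is at most $N_0$.

We claim that $W'\subseteq Z_\rho$ for each $\rho\in\cR$. Let $h\in W'$, let $\sigma\supset\rho$ with $\sigma\setminus\rho\in L_\rho$, and suppose that $h(\tau)=1$ for an outer ridge $\tau$ of $\sigma$. Then $\tau$ is clean. Another ridge of $\sigma$ contains $\rho$, so $\rho$ is the only member of $\cR$ in the ball, and $\tau\notin S$. As $\tau$ is firm away from $\sigma$, it is supported by some $\sigma'\ne\sigma$. A ray of $h$ starting with $\tau,\sigma'$ ends in a fork on which $h$ is non-zero, and thus in $S$. This contradicts~\eqref{eq:star} and proves the claim.

Consequently, the elements of $W'$ that vanish on $F\cap S$ form a subspace of codimension at most $\sum_\rho z_\rho$, which is $o(n^k)$ by Lemma~\ref{lem:rigid}. Such an element vanishes on all forks. By Lemma~\ref{lem:ray} it vanishes on all clean firm ridges, and hence on all of $F$. So the restriction of $W$ to $F$ has dimension at most $N_0+o(n^k)$.

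Finally, whp $\bY$ has at most $cn^k$ simplices. There are then at most $\exp(C\eta\log(1/\eta)n^k)$ choices for $O$, and $2^{O(n^{k-1})}$ choices for $\cR$. By Step~2 there are at most $\exp(C\alpha\eps\log(1/\eps)n^k)$ choices for $D$. Together with Steps~1 and~3, this proves the lemma.
\end{proof}

\subsection{Sprinkling: proof of Lemma~\ref{lem:gap}}\label{sec:sprinkle}

Condition on $\bY$ satisfying Lemmas~\ref{lem:dense} and~\ref{lem:count}. Property~\ref{gap:sample} is the first part of Lemma~\ref{lem:dense}. We may couple $\cY_{c/n}$ so that it contains both $\bY$ and an independent copy $\cY'$ of $\cY_{(c-\bar c)/n}$.

Suppose that $g$ violates~\ref{gap:gap}. After adding a coboundary we have $\|g\|_F\le\eps$, so the restriction of $g$ to $F$ lies in $\mathcal A$. This restriction determines $d_F(g)$ and the set of full odd sets. Since $d_F(g)\ge\eps/2$, Lemma~\ref{lem:dense} gives at least $\eps n^{k+1}/C$ such sets. For small $\eps$, the expected number of them in $\cY'$ is at least $2\eta n^k$. By the Chernoff bound, $\cY'$ contains at most $\eta n^k$ of them with probability at most $\exp(-\eps n^k/C)$. Therefore~\ref{gap:gap} fails with probability at most
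\[
\exp\Bigl(\bigl(C\alpha\log(1/\eps)-1/C\bigr)\eps n^k\Bigr).
\]
As $\alpha$ is a fixed positive power of $\eps$, this is $o(1)$ if $\eps$ is sufficiently small.\qed

\section{Proofs of main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

For $c<\theta_k$, statement~\ref{main:sub} is Lemma~\ref{lem:sub}. Increasing $c$ by a constant $\zeta>0$ whp adds at most $\zeta n^k$ simplices, so the case $c=\theta_k$ follows as well.

For~\ref{main:super} we follow Gromov's construction of a chain homotopy~\cite{Gromov}, in the form given in~\cite{DKW}. Lemma~\ref{lem:gap} takes the place of expansion in the top dimension. Let $\eps$ be small, and assume that $F$ and $\eta$ are as in that lemma. Suppose that $f\colon\cY_p\to\RR^k$ covers every point by at most $\eta n^k$ many $k$-simplices. By compactness this remains true after a small perturbation. We may thus assume that $f$ is defined on the whole $k$-skeleton of $\Delta$ and is generic on a subdivision.

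By Lemma~\ref{lem:generic}, for $j\le k-1$ each point of $\RR^k$ lies in the images of a proportion $O(1/n)$ of the $j$-simplices of $\Delta$. By compactness, the same bound holds for the $j$-simplices whose images meet any set of sufficiently small diameter. Take a correspondingly fine triangulation of a large cube around the image of $f$, in general position with respect to $f$. Cone off its boundary to obtain a triangulation $\mathcal T$ of the sphere $\RR^k\cup\{\infty\}$.

For an $i$-simplex $s$ of $\mathcal T$, let $\phi(s)\in C^{k-i}$ assign to each $(k-i)$-simplex the parity of the number of its points that $f$ maps into $s$. Extend $\phi$ linearly. General position gives
\begin{equation}\label{eq:phi}
\delta\phi(s)=\phi(\partial s)\quad\text{and}\quad\|\phi(s)\|=O(1/n)\qquad\text{if }\dim s\ge1 .
\end{equation}
Moreover $\phi(\infty)=0$, and the sum of $\phi(s)$ over all $k$-simplices $s$ is the constant cochain $\mathbf 1\in C^0$.

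Let $z$ be a vertex of $\mathcal T$, and let $\infty=z_0,z_1,\dots,z_t=z$ be a path. The cochains $g_l:=\sum_{i=1}^l\phi(z_{i-1}z_i)$ satisfy $\delta g_l=\phi(z_l)$. So each of them has at most $\eta n^k$ odd simplices in $\cY_p$. We have $d_F(g_0)=0$, and $d_F(g_l)$ changes by $O(1/n)$ in each step. By Lemma~\ref{lem:gap}~\ref{gap:gap} it stays below $\eps/2$. Adding a coboundary to $g_t$, we obtain $H(z)\in C^{k-1}$ with
\[
\delta H(z)=\phi(z)\qquad\text{and}\qquad\|H(z)\|_F<\eps/2 .
\]

We now treat the $i$-simplices $s$ of $\mathcal T$ for $i=1,\dots,k$ in turn, extending $H$ linearly. Put
\[
b_s:=\phi(s)+H(\partial s)\in C^{k-i}.
\]
By~\eqref{eq:phi} and the previous step, $\delta b_s=0$. If $i<k$, use Proposition~\ref{prop:fill} to choose $H(s)$ with $\delta H(s)=b_s$ and $\|H(s)\|\le\|b_s\|$.

For $i=1$, the cochain $b_s$ is a coboundary with $\|b_s\|_F\le\eps+o(1)$. Hence $\|b_s\|\le C\eps+o(1)$ by Lemma~\ref{lem:gap}~\ref{gap:sample}. By induction, $\|b_s\|\le(i+1)!\,C\eps+o(1)$ for all $i$, and we choose $\eps$ so that this is less than $1$. For $i=k$, the $0$-cocycle $b_s$ is constant, and so it is zero. Summing over all $k$-simplices of $\mathcal T$ gives
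\[
\mathbf 1=\sum_s\phi(s)=H\Bigl(\sum_s\partial s\Bigr)=0,
\]
a contradiction. The statements for $\cG_p$ follow from $\ov(\cG_p)=\ov(\cY_p)$.\qed

\subsection{Proof of Corollary~\ref{cor:fibre}}

Compose the given map with a generic map to $\RR^k$. By Lemma~\ref{lem:generic}, each fibre of the composition is a union of at most $2^{k^2}$ fibres of the given map. Now apply Theorem~\ref{thm:main}~\ref{main:super}.\qed

\subsection{Proof of Corollary~\ref{cor:acycle}}

By Lemma~\ref{lem:constants} we can choose $c$ with $\theta_k<c<c_k^*$. Order the $(k+1)$-sets by independent uniform birth times in $[0,1]$, so that those born by time $c/n$ form $\cY_{c/n}$. Exactly $\beta(\cY_{c/n};\RR)$ of them are rejected, which is $o(n^k)$ whp by Theorem~\ref{thm:LP}. The acycle therefore has overlap number at least $\ov(\cY_{c/n})-o(n^k)$, and Theorem~\ref{thm:main}~\ref{main:super} applies.\qed

\section{Concluding remarks}\label{sec:remarks}

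\subsection{The size of the overlap number}

For $c<\theta_k$ we have shown only that $\ov(\cY_{c/n})=o(n^k)$. The simplices at a single vertex give a lower bound of order $n^{k-1}$, and we expect the truth to be $n^{k-1+o(1)}$. For $c>\theta_k$, Theorem~\ref{thm:main}~\ref{main:sub} implies that whp $\ov(\cY_{c/n})\le(c-\theta_k)n^k$, so the transition is continuous. Does $\ov(\cY_{c/n})/n^k$ converge, and how does the limit behave as $c$ decreases to $\theta_k$?

\subsection{Other targets and models}

One may also ask for large fibres of maps to $\RR^j$ with $j<k$. For $\cG_p$ the natural range is then $p=\Theta(n^{j-k-1})$, where a $(j-1)$-simplex lies in a bounded number of $k$-simplices on average. The same question arises for random clique complexes. In both settings the simplices of the relevant dimension are dependent, so the calculations of Sections~\ref{sec:links} and~\ref{sec:super} do not apply as they stand. It would be interesting to know whether collapses and vertex links still determine the threshold.

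\end{document}
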